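\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Definition}[Proposition]{Definition}
\numberwithin{equation}{section}

\title[Gibbs-Markov structures with optimal tails]{Gibbs-Markov structures with
optimal tails for partially hyperbolic attractors with mostly expanding central
direction}
\author{Claude}
\date{Autonomous unpublished manuscript}

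\begin{document}

\begin{abstract}
Let $K$ be a partially hyperbolic set with splitting $E^s\oplus E^{cu}$, where
$E^{cu}$ is non-uniformly expanded on a local unstable disk. Alves and Pinheiro
proved that a tail $O(n^{-\tau})$ for the expansion time yields a Gibbs-Markov
structure whose return time has tail $O(n^{-\tau})$. We obtain $O(n^{-\tau-1})$,
which is optimal, from an inequality valid for every rate. Correlations and large
deviations then decay one power faster than was known, and the Central Limit
Theorem holds for $\tau>1$ instead of $\tau>2$. We also prove an exact converse to
Young's theorem in this setting: a mixing SRB measure with positive exponents along
$E^{cu}$ has correlations $O(n^{-\tau})$ for H\"older observables if and only if it
comes from a Gibbs-Markov structure with tail $O(n^{-\tau-1})$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

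A non-uniformly hyperbolic system often becomes uniformly hyperbolic when it is
observed only at suitable return times. Young \cite{Y1,Y2} made this principle
quantitative. If the returns form a \emph{Gibbs-Markov structure} whose return time
has tail $O(n^{-\tau-1})$, then correlations decay as $O(n^{-\tau})$, and by work of
Sarig \cite{S} and Gou\"ezel \cite{G1} this rate cannot be improved. The difficulty
lies in finding a structure with the smallest tail that the dynamics allows.

The general constructions take as input the \emph{expansion time}, after which an
orbit exhibits a prescribed average expansion. For non-invertible maps they are due
to Alves, Luzzatto and Pinheiro \cite{ALP} and to Gou\"ezel \cite{G2}. For the
attractors of type $E^s\oplus E^{cu}$ studied in \cite{ABV}, Alves and Pinheiro
\cite{AP2} showed that a tail $O(n^{-\tau})$ for the expansion time gives a tail
$O(n^{-\tau})$ for the return time. Alves and Li \cite{AL} treated exponential and
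stretched exponential rates. Integrable return times were obtained in \cite{ADLP}
under a weaker expansion assumption and without transitivity. See \cite{Al} for an
account of these results.

The same constructions give partial converses to Young's theorem. Starting from
correlations $O(n^{-\tau})$ against bounded observables, Alves, Freitas, Luzzatto and
Vaienti \cite{AFLV} obtained the tail $O(n^{-\tau+1})$ for non-invertible maps, and
Bunimovich and Su \cite{BS} improved it to $O(n^{-\tau})$. For attractors of type
$E^s\oplus E^{cu}$, Alves and Matias \cite{AM} deduced the tail $O(n^{-\tau})$ from
maximal large deviations of that order. Alves, Matias and Melbourne \cite{AMM} deduced
it from correlations $O(n^{-\tau})$ against all bounded observables that are constant
on stable leaves. The introduction of \cite{AMM} records two limitations of this
theory: one power of $n$ is lost, and decay of correlations between H\"older
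observables seems too weak a hypothesis to start from.

In this work we remove both limitations for attractors of type $E^s\oplus E^{cu}$.
Under the hypotheses of \cite{AP2} we obtain the tail $O(n^{-\tau-1})$, and we show
that it is optimal. We then prove that the same tail follows from correlations
$O(n^{-\tau})$ for smooth observables.

The gain has a simple origin. An excursion longer than $n$ spoils the expansion at
time $n$ whenever it starts before time $\eps n$. The number of opportunities to start
such an excursion is of order $n$, and they exclude one another. Hence a long
excursion is about $n$ times less likely than a failure of expansion. This mechanism
underlies the lower bounds for large deviations in \cite{MN1,Mel}. To apply it we need
a structure in which long excursions really do fail to expand. We use a selection
algorithm of the kind introduced in \cite{ADL,ADLP}, and prove that the number of
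hyperbolic times in one excursion has an exponential tail. That estimate is a variant
of those in \cite{G2,AL}, from which we take the idea of counting chains of nested
collars. We sum over the chains as in Khas'minskii's lemma, which makes the proof short.

\subsection*{Overview}
The rest of this introduction contains the definitions and the statements.
Section~\ref{s.prelim} collects standard facts on hyperbolic times and stable
holonomies. The structure is built in Section~\ref{s.GM}, and its tail is estimated in
Section~\ref{s.decay}. The converse to Young's theorem is proved in
Section~\ref{s.converse}, and Section~\ref{s.example} gives examples showing optimality.

\subsection{Gibbs-Markov structures}\label{ss.GM}
Let $f$ be a $C^{1+}$ diffeomorphism of a Riemannian manifold $M$, that is, one with
H\"older derivative. We write $\leb_\gamma$ for the volume on a submanifold $\gamma$.
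An embedded $C^1$ disk is \emph{unstable} (\emph{stable}) if the backward (forward)
orbits of any two of its points are asymptotic. A \emph{continuous family} is a family
of pairwise disjoint disks parametrized by a compact set, continuously in the $C^1$
topology.

Let $\Gamma^u$ and $\Gamma^s$ be continuous families of unstable and stable disks of
complementary dimensions. Suppose that each disk of one family meets each disk of the
other exactly once, and transversally. Then
$\Lambda=(\bigcup\gamma^u)\cap(\bigcup\gamma^s)$ is said to have a \emph{product
structure}. Replacing $\Gamma^s$ by a subfamily gives an \emph{$s$-subset}, and
replacing $\Gamma^u$ by a subfamily gives a \emph{$u$-subset}. We denote by
$\gamma^s(x),\gamma^u(x)$ the disks through $x$, and by $J^uf^n$ the Jacobian of $f^n$
along unstable disks. We call $\Lambda$ a \emph{Gibbs-Markov structure} if the following
hold for some $C,\alpha_0>0$ and $0<\beta<1$.

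\begin{enumerate}
\item[(P$_1$)] \emph{Markov.} There are disjoint $s$-subsets $\Lambda_1,\Lambda_2,\dots$
with $\leb_\gamma(\bigcup\Lambda_i)=\leb_\gamma(\Lambda)>0$ for all $\gamma\in\Gamma^u$,
and integers $R_i\ge1$ such that $f^{R_i}(\Lambda_i)$ is a $u$-subset and, for
$x\in\Lambda_i$,
\[
f^{R_i}(\gamma^s(x))\subset\gamma^s(f^{R_i}x),\qquad
f^{R_i}(\gamma^u(x))\supset\gamma^u(f^{R_i}x).
\]
\item[(P$_2$)] \emph{Contraction.} $\dist(f^nx,f^ny)\le C\beta^n$ for
$y\in\gamma^s(x)$ and $n\ge1$.
\item[(P$_3$)] \emph{Backward contraction.} If $x,y\in\Lambda_i$, $y\in\gamma^u(x)$ and
$0\le n<R_i$, then $\dist(f^nx,f^ny)\le C\beta^{R_i-n}\dist(f^{R_i}x,f^{R_i}y)$. For
$n=0$ this holds with $C=1$.
\item[(P$_4$)] \emph{Bounded distortion.} For such $x,y$,
\[
\log\big(J^uf^{R_i}(x)/J^uf^{R_i}(y)\big)\le C\dist(f^{R_i}x,f^{R_i}y)^{\alpha_0}.
\]
\item[(P$_5$)] \emph{Regularity of the foliations.} For $x,y\in\Lambda$ with
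$y\in\gamma^s(x)$ and $n\ge0$, we have
$\log\prod_{i\ge n}J^uf(f^ix)/J^uf(f^iy)\le C\beta^n$. For $\gamma,\gamma'\in\Gamma^u$,
the stable holonomy $\Theta\colon\gamma\cap\Lambda\to\gamma'\cap\Lambda$ is absolutely
continuous, with Jacobian $\prod_{i\ge0}J^uf(f^ix)/J^uf(f^i\Theta x)$.
\end{enumerate}

These are the conditions of \cite{AP2}. We have added the normalization in (P$_3$),
which makes (P$_3$) and (P$_4$) hold uniformly over successive returns.

The \emph{return time} is defined by $R|\Lambda_i=R_i$. By \cite[Section~2]{Y1}, the map
$f^R$ preserves a probability $\nu$ with absolutely continuous conditional measures on
unstable disks. Its projection along stable disks to any $\gamma\cap\Lambda$ has a density
bounded away from zero and infinity. If $R$ is integrable, then
\[
\mu_\Lambda=\frac1{\int R\,d\nu}\sum_{j\ge0}f^j_*\big(\nu|\{R>j\}\big)
\]
is an ergodic \emph{SRB measure}: it is invariant, with absolutely continuous conditional
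measures on unstable manifolds. Moreover, $\leb_\gamma$ almost every point of
$\gamma\cap\Lambda$ is generic for $\mu_\Lambda$.

\subsection{Partially hyperbolic attractors}
A compact set $K=f(K)$ is \emph{partially hyperbolic} if it has a continuous invariant
splitting $T_KM=E^s\oplus E^{cu}$ such that, for some metric, some $\lambda<1$ and all
$x\in K$,
\[
\|Df|E^s_x\|\le\lambda,\qquad \|Df|E^s_x\|\cdot\|Df^{-1}|E^{cu}_{f(x)}\|\le\lambda .
\]
A \emph{local unstable disk} is an unstable disk of dimension $\dim E^{cu}$. Put
\[
\varphi(x)=\log\|Df^{-1}|E^{cu}_x\|,\qquad S_n\varphi=\sum_{j=0}^{n-1}\varphi\circ f^j .
\]
Given $c>0$, the \emph{expansion time} $\cE(x)$ is the least $N\ge1$ such that
$S_n\varphi(x)<-cn$ for all $n\ge N$. For a local unstable disk $D\subset K$ we set
\[
\ell_n=\leb_D\{S_n\varphi\ge-cn\},\qquad\text{so that}\qquad \ell_n\le\leb_D\{\cE>n\}.
\]

\begin{maintheorem}\label{t.A}
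Let $f$ be a $C^{1+}$ diffeomorphism with a partially hyperbolic set $K$. Assume that
$\ell_n\to0$ for some local unstable disk $D\subset K$ and some $c>0$. Then there are a
Gibbs-Markov structure $\Lambda\subset K$ with integrable return time and constants
$C,a>0$ such that
\[
\leb_\gamma\{R>n\}\le C\Big(\frac{\ell_n}{n}+e^{-an}\Big)
\qquad\text{for all $n\ge1$ and $\gamma\in\Gamma^u$.}
\]
In particular, if $\leb_D\{\cE>n\}=O(n^{-\tau})$ with $\tau>0$, then
$\leb_\gamma\{R>n\}=O(n^{-\tau-1})$.
\end{maintheorem}

\begin{Remark}
No regularity of the sequence $\ell_n$ is required, and $K$ need not be transitive. Thus
Theorem~\ref{t.A} contains the main theorems of \cite{AP2} and \cite{AL}, and covers all
intermediate rates.
\end{Remark}

\begin{Remark}
For each $\tau>0$ there is a transitive example with $\leb_D\{\cE>n\}=O(n^{-\tau})$ in
which no Gibbs-Markov structure has tail $o(n^{-\tau-1})$; see Proposition~\ref{p.sharp}.
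\end{Remark}

\subsection{Limit laws}\label{ss.laws}
For an invariant probability $\mu$, the \emph{correlations} and the \emph{large
deviations} are
\begin{align*}
\cC_n(\psi,\xi)&=\Big|\int(\psi\circ f^n)\,\xi\,d\mu-\int\psi\,d\mu\int\xi\,d\mu\Big|,\\
\cD_n(\psi,\eps)&=\mu\Big\{\Big|\frac1nS_n\psi-\int\psi\,d\mu\Big|>\eps\Big\}.
\end{align*}
Suppose that $\mu=\mu_\Lambda$, that $\gcd\{R_i\}=1$ and that
$\leb_\gamma\{R>n\}=O(n^{-\tau-1})$ with $\tau>0$. For H\"older observables it is then known
that $\cC_n=O(n^{-\tau})$ \cite{AP1,KKM} and $\cD_n=O(n^{-\tau})$ \cite{MN1,Mel,AMM}. If
$\tau>1$, the Central Limit Theorem \cite{AP1} and the vector-valued almost sure invariance
principle \cite{MN2} also hold. So Theorem~\ref{t.A} has the following consequences for
$\mu_\Lambda$. We state them for $\gcd\{R_i\}=1$; in general they apply to a power of $f$.

\begin{maincorollary}[Decay of Correlations and Large Deviations]
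If $\ell_n=O(n^{-\tau})$ with $\tau>0$, then $\cC_n(\psi,\xi)=O(n^{-\tau})$ and
$\cD_n(\psi,\eps)=O(n^{-\tau})$ for all H\"older $\psi,\xi$ and all $\eps>0$.
\end{maincorollary}

\begin{maincorollary}[Central Limit Theorem and Invariance Principle]
If $\ell_n=O(n^{-\tau})$ with $\tau>1$, then every H\"older $\psi\colon M\to\mathbb R^k$ with
nonsingular limit covariance satisfies the Central Limit Theorem and the almost sure
invariance principle.
\end{maincorollary}

In \cite{AP2} the rates are $O(n^{-\tau+1})$, and the limit theorems require $\tau>2$. Our
last result shows that nothing further is lost in the construction.

\begin{maintheorem}[Converse to Young's Theorem]\label{t.D}
Let $f$ be a $C^{1+}$ diffeomorphism with a partially hyperbolic set $K$. Let $\mu$ be a mixing
SRB measure on $K$ whose Lyapunov exponents along $E^{cu}$ are all positive. Then there is a
Gibbs-Markov structure $\Lambda\subset K$ with $\mu_\Lambda=\mu$ such that, for every $\tau>0$,
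the following are equivalent:
\begin{enumerate}
\item $\leb_\gamma\{R>n\}=O(n^{-\tau-1})$ for $\gamma\in\Gamma^u$;
\item $\cC_n(\psi,\xi)=O(n^{-\tau})$ for all H\"older $\psi,\xi$;
\item $\cC_n(\psi,\psi)=O(n^{-\tau})$ for all $\psi\in C^\infty(M)$;
\item $\cD_n(\psi,\eps)=O(n^{-\tau})$ for all H\"older $\psi$ and all $\eps>0$.
\end{enumerate}
\end{maintheorem}

The implied constants may depend on the observables in any way. Our proof of
(3)$\Rightarrow$(1) is specific to polynomial rates, and we make no claim about its exponential
analogue.

\section{Preliminaries}\label{s.prelim}

The material of this section is standard; see \cite{ABV,Al,HPS}. Until the end of
Section~\ref{s.decay} we work under the assumptions of Theorem~\ref{t.A}. The letters $C$ and
$a$ denote positive constants that may change from line to line.

The splitting is H\"older continuous on $K$ (see \cite[Section~3.5]{AP2}), and hence so are
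$\varphi$ and $\log|\det Df|E^{cu}|$. We set
\[
b=c/5,\qquad L=\max\{c,\sup|\varphi|\},\qquad \theta=b/(2L),\qquad\sigma=e^{-b/2}.
\]

\begin{Definition}
Let $i\in\{1,2,3,4\}$. We say that $n\ge1$ is a \emph{hyperbolic time of level $i$} for
$x\in K$, and write $x\in H^i_n$, if
\[
\sum_{j=n-k+1}^n\varphi(f^jx)\le-ibk\qquad\text{for all }1\le k\le n .
\]
We put $N_n(x)=\#\{1\le k\le n: x\in H^4_k\}$.
\end{Definition}

Note that $f^j(H^i_n)\subset H^i_{n-j}$ for $0\le j<n$, and that
$H^i_n\cap f^{-n}(H^i_k)\subset H^i_{n+k}$. The next statement is Pliss' lemma.

\begin{Lemma}\label{l.pliss}
If $n\ge4L/b$ and $S_n\varphi(x)<-cn$, then $N_n(x)\ge\theta n$.
\end{Lemma}

\begin{proof}
Let $a_k=\sum_{j=1}^k(\varphi(f^jx)+4b)$, so that $a_0=0$ and $a_n\le-bn+2L\le-bn/2$. The
running minimum of $(a_k)$ drops by at most $L$ in one step. If it drops at step $k$, then
$x\in H^4_k$.
\end{proof}

Since $\ell_n\to0$, Fatou's lemma shows that almost every $x\in D$ satisfies
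$S_n\varphi(x)<-cn$ infinitely often. Therefore
\begin{equation}\label{e.infinite}
\text{for $j\ge0$, almost every point of $f^j(D)$ lies in infinitely many $H^4_n$.}
\end{equation}

Consider the continuous metric on $T_KM$ that agrees with the given one on $E^s$ and on
$E^{cu}$ and makes them orthogonal. We shall measure lengths and volumes in a close smooth
approximation of it, keeping $\varphi$ unchanged and increasing $\lambda<1$ slightly. Fix a
forward invariant cone field around $E^{cu}$, so narrow that
\begin{equation}\label{e.cone}
\|Df^{-1}v\|\le e^{\varphi(x)+b/2}\|v\|\qquad\text{for $v$ in the cone at $x\in K$.}
\end{equation}
A \emph{$cu$-disk of radius $r$ centred at $x$} is a disk contained in $K$, tangent to the cone
field, of the form
\[
W=\exp_x\{v+w(v): v\in E^{cu}_x,\ \|v\|\le r\},
\]
where $w$ is a $C^1$ map into $E^s_x$ with $w(0)=0$. We write $W(r')$ for the concentric disk of
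radius $r'$, and $W^s_r(x)$ for the closed ball of radius $r$ about $x\in K$ in its strong stable
manifold. With the cone narrow enough, we fix $\delta>0$ so small that the following hold. All
our $cu$-disks will have radius at most $\delta$.

\begin{enumerate}
\item[(G$_1$)] $|\varphi(x)-\varphi(y)|\le b$ if $\dist(x,y)\le3\delta$, and
$f(W^s_r(x))\subset W^s_{\lambda r}(fx)$ if $r\le3\delta$.
\item[(G$_2$)] In exponential charts of radius $10\delta$ at points of $K$, $cu$-disks and local
stable manifolds are graphs of slope at most $1/100$ over $E^{cu}$ and $E^s$. On a $cu$-disk, the
intrinsic distance, the ambient distance and the distance between the parameters $v$ agree up to a
factor $1.1$. A set $W^s_{3\delta}(x)$ meets a $cu$-disk $W$ at most once. If $W$ has radius $r$
and its centre is at distance $t\le r/2$ from $x$, then they do meet, in $W(2t)\cap W^s_{2t}(x)$.
\item[(G$_3$)] Two distinct points of $K$ joined in such a chart by a segment of slope at most
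$1/100$ over $E^s$ do not stay $3\delta$-close under all negative iterates.
\end{enumerate}

Property (G$_3$) holds because $f^{-1}$ preserves cones around $E^s$ and expands their $E^s$
component. By Baire's theorem, some subdisk $D'\subset D$ satisfies
$\operatorname{diam}f^{-n}(D')\le2\delta$ for all large $n$. By (G$_3$), it is transverse to $E^s$.
Shrinking $D$ does not increase $\ell_n$, so we may assume that $D$ is compact and transverse to
$E^s$. Then $f^j(D)$ is tangent to the cone field for all large $j$.

If $E$ is a subspace of dimension $\dim E^{cu}$ in the cone at $x$, then projection along $E^s$
conjugates $Df^n|E$ to $Df^n|E^{cu}_x$. Hence
\begin{equation}\label{e.det}
C^{-1}\le\frac{|\det Df^n|E|}{|\det Df^n|E^{cu}_x|}\le C\qquad\text{for all }n\ge0 .
\end{equation}

\begin{Proposition}\label{p.holonomy}
There are $C,\alpha_1>0$ such that, for any $cu$-disks $W,W'$, the holonomy
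$\Theta(x)=W^s_\delta(x)\cap W'$ has the following properties on its domain in $W$.
\begin{enumerate}
\item It is injective, and $\dist(\Theta x,\Theta y)\le C\dist(x,y)^{\alpha_1}$.
\item It is absolutely continuous, with Jacobian
\[
\lim_{n\to\infty}\frac{|\det Df^n|T_xW|}{|\det Df^n|T_{\Theta x}W'|}\in[C^{-1},C].
\]
\end{enumerate}
\end{Proposition}

\begin{proof}
Absolute continuity and the formula for the Jacobian are classical; see \cite[Section~8.6]{BP}.
The bounds follow from \eqref{e.det}, the H\"older continuity of $\log|\det Df|E^{cu}|$ and the
contraction of stable manifolds. Injectivity follows from (G$_2$).

Let $r=\dist(x,y)$, which we may assume to be at most $\delta$, and let $A>1$ be a large Lipschitz
constant for $f^{\pm1}$ near $K$. While $A^jr\le\delta$, the orbits of $x,y,\Theta x,\Theta y$ stay
$3\delta$-close, and the chord from $f^j\Theta x$ to $f^j\Theta y$ stays close to $E^{cu}$ in
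direction. Its length is at most $A^jr$ plus two stable distances. Pulling it back and using
domination, we get $\dist(\Theta x,\Theta y)\le A^{2j}r+2\delta\lambda^j$. Now take the largest $j$
with $A^{2j}r\le\delta\lambda^j$.
\end{proof}

A \emph{pre-disk of order $n$} is a set $V\subset H^1_n$, contained in a disk tangent to the cone
field, such that $f^n(V)$ is a $cu$-disk of radius $\delta$. We write $V(r)$ for the part of $V$
mapped onto the concentric disk of radius $r$. By \eqref{e.cone},
\begin{equation}\label{e.back}
\text{$f^{-k}$ multiplies lengths of curves in $f^n(V)$ by at most $\sigma^k$, for $0\le k\le n$.}
\end{equation}
Together with \eqref{e.det} and H\"older continuity, this gives \emph{bounded distortion}: the
Jacobian of $f^n|V$ varies by at most a uniform factor. If $V'\subset f^n(V)$ is a pre-disk of order
$n'$, then $f^{-n}(V')$ is a pre-disk of order $n+n'$.

We put $\rho=\delta/1000$ and fix a large $n_0$, with $\sigma^{n_0},\lambda^{n_0}\le1/1000$.

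\begin{Lemma}\label{l.predisk}
Let $i\in\{2,3\}$, $n\ge n_0$ and $x\in H^i_n$. Let $W$ be a $cu$-disk of radius $2\delta\sigma^n$
centred at $y\in W^s_\delta(x)$. Then $W$ contains a pre-disk $V\subset H^{i-1}_n$ of order $n$ whose
image is centred at $f^ny\in W^s_\rho(f^nx)$.
\end{Lemma}

\begin{proof}
We argue as in \cite[Lemma~2.7]{ABV}. Take a curve in $f^n(W)$ that starts at $f^ny$ and has length at
most $3\delta/2$. By induction on $k\le n$, using \eqref{e.cone} and (G$_1$), its $k$th preimage has
length at most
\[
\frac{3\delta}2\exp\sum_{j=n-k+1}^n\Big(\varphi(f^jx)+\frac{3b}2\Big)\le\frac{3\delta}2\sigma^k,
\]
and so lies within $3\delta$ of $f^{n-k}x$. Taking $k=n$, we see that the curve does not reach the
boundary of $f^n(W)$. Thus $f^n(W)$ contains a $cu$-disk of radius $\delta$ centred at $f^ny$, all of
whose points lie on such curves. By (G$_1$), its preimage is contained in $H^{i-1}_n$.
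\end{proof}

\section{Gibbs-Markov structure}\label{s.GM}

We first find a reference disk to which orbits can return shortly after each hyperbolic time. We then
partition that disk, and finally spread the partition along stable leaves.

\subsection{Returning disks}

\begin{Proposition}\label{p.return}
There are $j_0,N_0\ge0$ and a $cu$-disk $W_0\subset f^{j_0}(D)$ of radius $\delta$, with centre $p$, such
that $\Delta=W_0(\rho)$ has the following property. For all $n\ge n_0$ and $x\in\Delta\cap H^3_n$ there
are pre-disks $V'\subset V\subset W_0$ such that:
\begin{enumerate}
\item $V$ has order $n$, and $f^n(V)$ is centred at $f^nx$;
\item $V'$ has order $R\in[n,n+N_0]$, with $V'\subset H^2_R$ and $V'(\delta/10)\subset V(\delta/10)$;
\item the centre of $f^R(V')$ is within $2\rho$ of $p$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Partition $K$ into finitely many sets of diameter at most $\rho$. Call such a set $Q$ a \emph{vertex} if it
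contains the centre of a $cu$-disk of radius $\delta$ lying in a forward iterate of $D$, and fix one such
disk $W_Q$. Vertices exist by \eqref{e.infinite} and Lemma~\ref{l.predisk}. Draw an arrow $Q\to Q'$ if there
are $n'\ge n_0$ and $x'\in W_Q(\rho)\cap H^3_{n'}$ with $f^{n'}x'\in Q'$. In that case $Q'$ is a vertex, by
Lemma~\ref{l.predisk}. Fix one pair $(x',n')$ for each arrow, and let $N_0$ be the sum of the times $n'$.

Suppose that $Q\to Q'$, and let $W$ be any $cu$-disk of radius $\delta$ centred within $\rho$ of $Q$. Its
centre is within $4\rho$ of $x'$, so $W^s_\delta(x')$ meets $W(8\rho)$. By Lemma~\ref{l.predisk},
\begin{itemize}
\item[$(*)$] $W(\delta/10)\cap H^2_{n'}$ contains a pre-disk of order $n'$ whose image is centred within
$\rho$ of $Q'$.
\end{itemize}

A finite directed graph has a vertex $Q_0$ that can be reached from every vertex reachable from $Q_0$. Take
$W_0=W_{Q_0}$. Given $x$ and $n$, Lemma~\ref{l.predisk} provides $V\subset H^2_n$ as in (1). The element $Q_1$
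containing $f^nx$ satisfies $Q_0\to Q_1$. If $Q_1=Q_0$, take $V'=V$. Otherwise choose a simple path from $Q_1$
to $Q_0$, apply $(*)$ along it starting with $W=f^n(V)$, and compose the resulting pre-disks.
\end{proof}

Let $m$ be the volume on $W_0$, normalized by $m(\Delta)=1$. For $x\in\Delta$, let $\gamma^s(x)$ be the part of
$W^s_\delta(x)$ that lies over the ball of radius $\delta/2$ in $E^s_p$, in the chart at $p$. It contains
$W^s_{\delta/3}(x)$. These disks form a continuous family $\Gamma^s$. We denote their union by $\cC$, and the
projection along them by $\pi\colon\cC\to\Delta$.

\subsection{Partition on the reference leaf}
For each $n\ge n_0$ and $x\in\Delta\cap H^3_n$, fix $V,V',R$ as in Proposition~\ref{p.return}. We call
\[
\omega=V'\cap f^{-R}(\cC)
\]
a \emph{candidate}, and attach to it the data $n(\omega)=n$, $R(\omega)=R$ and $V_\omega=V$. By (G$_2$), each
$\gamma^s(z)$ meets $f^R(V')$ exactly once, in $f^R(V'(7\rho))\cap W^s_{7\rho}(z)$. Hence
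$\omega\subset V_\omega(\delta/10)$, and $\pi\circ f^R$ maps $\omega$ homeomorphically onto $\Delta$. By
Proposition~\ref{p.holonomy}, the volume of $f^R(\omega)$ is bounded below.

For $n=n_0,n_0+1,\dots$ in turn, select a maximal family of candidates with $n(\omega)=n$ that are contained in
$\Delta$, pairwise disjoint, and disjoint from those selected before. Each such family is finite, by the volume
bound. Let $\cP$ be the set of all selected candidates. On $\omega\in\cP$ we set $R=R(\omega)$ and
$F=\pi\circ f^{R(\omega)}$. On the rest of $\Delta$ we set $R=\infty$.

For $y,z\in W_0$, let $\dist_n(y,z)$ be the distance from $f^ny$ to $f^nz$ inside $f^n(W_0)$. For $\omega\in\cP$
and integers $t\ge0$, define the \emph{collars}
\begin{align*}
A_t(\omega)&=\{y\in W_0\setminus\omega:\ \dist_{n(\omega)}(y,\omega)\le\delta\sigma^t/4\},\\
A^+_t(\omega)&=\{y\in W_0\setminus\omega:\ \dist_{n(\omega)}(y,\omega)\le3\delta\sigma^t/4\}.
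\end{align*}
A curve in $f^{n(\omega)}(W_0)$ of length at most $4\delta/5$ that starts in $f^{n(\omega)}(\omega)$ stays in
$f^{n(\omega)}(V_\omega)$. In particular, both collars are contained in $V_\omega$.

\begin{Lemma}\label{l.collar}
There are $C_1>0$ and $0<\zeta<1$ such that the following hold.
\begin{enumerate}
\item Let $n\ge n_0$ and $x\in\Delta\cap H^3_n$. If $R(x)>n+N_0$ and $\dist_0(x,\partial\Delta)>\delta\sigma^n$,
then $x\in A_{n-n(\omega)}(\omega)$ for some $\omega\in\cP$ with $n(\omega)\le n$.
\item If $A_t(\omega)\cap A_{t'}(\omega')\ne\emptyset$ and $n(\omega')>n(\omega)+t$, then
$\omega'\subset A^+_t(\omega)$.
\item $m(A^+_t(\omega))\le C_1\zeta^t\,m(\omega)$ for all $\omega\in\cP$ and $t\ge0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $\tilde\omega$ be the candidate associated to $x$ and $n$. Both $x$ and $\tilde\omega$ lie in
$V_{\tilde\omega}(\delta/10)$. So \eqref{e.back} gives $\dist_k(x,y)\le\delta\sigma^{n-k}/4$ for all
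$y\in\tilde\omega$ and $0\le k\le n$. Taking $k=0$, we get $\tilde\omega\subset\Delta$. By maximality,
$\tilde\omega$ meets some $\omega\in\cP$ with $n(\omega)\le n$. We have $x\notin\omega$, because
$R(\omega)\le n+N_0$. Now take $k=n(\omega)$.

(2) Let $x$ be in both collars and let $y\in\omega'$. Their images under $f^{n(\omega')}$ are joined in
$f^{n(\omega')}(V_{\omega'})$ by a curve of length at most $\delta/2$. By \eqref{e.back},
$\dist_{n(\omega)}(x,y)\le\delta\sigma^t/2$. Also $y\notin\omega$, since $\omega'\neq\omega$. Hence
$y\in A^+_t(\omega)$.

(3) Let $R=R(\omega)$, and let $V'$ be the pre-disk that defines $\omega$. Since $R-n(\omega)\le N_0$, the map $f^R$
has bounded distortion on $V_\omega$, and $f^R(V_\omega)$ has bounded volume. The volume of $f^R(\omega)$ is bounded
below. It is therefore enough to bound the volume of $f^R(A^+_t(\omega))$ by $C\zeta^t$ for $t$ larger than a uniform
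constant.

This set is disjoint from $f^R(\omega)$ and lies within intrinsic distance $C\sigma^t$ of it. For large $t$ it is thus
contained in $f^R(V'(10\rho))$. The holonomy from this disk to $W_0$ is well defined and injective, and it maps
$f^R(\omega)$ onto $\Delta$. By Proposition~\ref{p.holonomy}(1), it maps $f^R(A^+_t(\omega))$ into the annulus
$W_0(\rho+C\sigma^{\alpha_1t})\setminus W_0(\rho)$. By Proposition~\ref{p.holonomy}(2), the required bound holds with
$\zeta=\sigma^{\alpha_1}$.
\end{proof}

The key property of $\cP$ concerns the number of hyperbolic times that occur up to the return,
\[
Z(x)=\#\{n\ge1:\ n\le R(x),\ x\in H^3_n\}.
\]

\begin{Proposition}\label{p.Z}
There are $C,a>0$ such that $m\{Z>n\}\le Ce^{-an}$ for all $n\ge1$.
\end{Proposition}

\begin{proof}
A \emph{chain through $x$} is a finite sequence $(\omega_1,t_1),\dots,(\omega_k,t_k)$ such that
$x\in A_{t_i}(\omega_i)$ for all $i$, and $n(\omega_{i+1})>n(\omega_i)+t_i$ for $i<k$. Put
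$\eps=(1-\zeta^{1/2})/(2C_1)$ and
\[
\Phi(x)=\sum_{\text{chains through }x}\ \prod_{i=1}^k\eps\,\zeta^{-t_i/2},
\]
where the empty chain contributes $1$.

Fix $k\ge1$ and $t_1,\dots,t_k$. By Lemma~\ref{l.collar}(2), every chain satisfies
$\omega_{i+1}\subset A^+_{t_i}(\omega_i)$. So the number of chains through $x$ with these $t_i$ has integral at most
\[
\sum_{\omega_1}\ \sum_{\omega_2\subset A^+_{t_1}(\omega_1)}\cdots
\sum_{\omega_k\subset A^+_{t_{k-1}}(\omega_{k-1})}m(A_{t_k}(\omega_k))\le\prod_{i=1}^kC_1\zeta^{t_i}.
\]
Here we summed from the inside out, using Lemma~\ref{l.collar}(3) and the disjointness of the elements of $\cP$. It
follows that
\[
\int_\Delta\Phi\,dm\le\sum_{k\ge0}\Big(\eps C_1\sum_{t\ge0}\zeta^{t/2}\Big)^k=2 .
\]
Choose $a_1>0$ such that $1+\eps\zeta^{-t/2}\ge e^{a_1(t+1)}$ for all $t\ge0$. A subsequence of a chain through $x$ is
again a chain through $x$. Hence every chain through $x$ satisfies
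\begin{equation}\label{e.Phi}
\Phi(x)\ge\prod_{i=1}^k\big(1+\eps\zeta^{-t_i/2}\big)\ge\exp\Big(a_1\sum_{i=1}^k(t_i+1)\Big).
\end{equation}

Let $I$ be a finite set of times $n$ for which $x$ satisfies the hypotheses of Lemma~\ref{l.collar}(1). Then $I$ is
covered by finitely many integer intervals $[n(\omega),n(\omega)+t]$ with $x\in A_t(\omega)$. Take a minimal subcover and
order it from left to right. The intervals in odd position are pairwise disjoint, and so are those in even position. One
of these two families gives a chain through $x$ with $\sum(t_i+1)\ge\#I/2$. By \eqref{e.Phi},
$\#I\le(2/a_1)\log\Phi(x)$. Therefore
\[
Z(x)\le n_0+N_0+1+Z_0(x)+\frac2{a_1}\log\Phi(x),
\]
where $Z_0(x)=\#\{n\ge1:\dist_0(x,\partial\Delta)\le\delta\sigma^n\}$. We have $m\{Z_0>n\}\le C\sigma^n$, and Markov's
inequality for $\Phi$ finishes the proof.
\end{proof}

In particular, $Z$ is finite almost everywhere. By \eqref{e.infinite}, so is $R$. Thus $\cP$ is a partition of $\Delta$
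up to a null set.

\subsection{Product structure}
Call a disk \emph{horizontal} if it is contained in $K$, is tangent to the cone field, meets $W^s_{8\rho}(p)$, and is a
graph over the ball of radius $\delta/2$ in $E^{cu}_p$, in the chart at $p$. By (G$_2$), a horizontal disk meets each
$\gamma^s(x)$ exactly once, and contains a $cu$-disk of radius $\delta/4$ centred at the intersection point. Let
$\gamma_0$ be the horizontal disk $W_0(\delta/2)$.

\begin{Lemma}\label{l.markov}
Let $\omega\in\cP$ and $R=R(\omega)$. Then $f^R(\gamma^s(x))\subset\gamma^s(Fx)$ for $x\in\omega$. For each horizontal
disk $\gamma$ there are a pre-disk $V\subset\gamma$ of order $R$ and a horizontal disk $\gamma_\omega\subset f^R(V)$ such
that
\[
f^R\big(\gamma\cap\pi^{-1}(\omega)\big)=\gamma_\omega\cap\cC .
\]
\end{Lemma}

\begin{proof}
For $x\in\omega$ we have $f^R(\gamma^s(x))\subset W^s_\rho(f^Rx)\subset W^s_{8\rho}(Fx)$. This proves the first claim, and
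shows that $f^R(\pi^{-1}\omega)$ lies within $10\rho$ of $p$.

Let $x\in\omega\subset H^2_R$ be the point with $Fx=p$, and let $y=\gamma^s(x)\cap\gamma$. Lemma~\ref{l.predisk} gives a
pre-disk $V\subset\gamma$ whose image is centred at $f^Ry\in W^s_{8\rho}(p)$. This image contains a horizontal disk
$\gamma_\omega$. The set $\gamma\cap\pi^{-1}(\omega)$ is connected and contains $y$. Its image lies within $20\rho$ of
$f^Ry$, and so avoids the boundary of $f^R(V)$. Hence it is contained in $V$. It follows that $f^R$ sends
$\gamma^s(z)\cap\gamma$ to $\gamma^s(Fz)\cap\gamma_\omega$ for each $z\in\omega$. Since $F(\omega)=\Delta$, we are done.
\end{proof}

Let $\Gamma^u$ be the family of horizontal disks that are tangent to $E^{cu}$ and whose points all satisfy
\begin{equation}\label{e.past}
\sum_{j=0}^{k-1}\varphi(f^{-j}y)\le-bk\qquad\text{for all }k\ge1 .
\end{equation}
By \eqref{e.cone} and the invariance of $E^{cu}$, the map $f^{-k}$ contracts these disks by $\sigma^k$, so they are
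unstable disks. By the continuity of $E^{cu}$ and the Arzel\`a--Ascoli theorem, $\Gamma^u$ is compact in the $C^1$ topology.

The family is not empty. Indeed, fix $\omega$ and apply the operation $\gamma\mapsto\gamma_\omega$ to $\gamma_0$ a total of
$n$ times. The resulting disk satisfies the inequalities \eqref{e.past} for $k\le nR(\omega)$, and its tangent spaces approach
$E^{cu}$ uniformly as $n\to\infty$, by domination. Any limit of these disks belongs to $\Gamma^u$.

If two disks of $\Gamma^u$ meet, then all backward iterates of their union have diameter less than $3\delta$. By (G$_3$), the
two graphs coincide. Thus $\Gamma^u$ is a continuous family, and together with $\Gamma^s$ it defines a set $\Lambda\subset K$
with a product structure.

We take as $s$-subsets the sets $\Lambda\cap\pi^{-1}(\omega)$, $\omega\in\cP$, with return times $R(\omega)$. If
$\gamma\in\Gamma^u$, then $\gamma_\omega\in\Gamma^u$, because the pre-disk of Lemma~\ref{l.markov} lies in
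$\gamma\cap H^1_{R(\omega)}$. Property (P$_1$) now follows from Lemma~\ref{l.markov} and Proposition~\ref{p.holonomy}(2), and
(P$_2$) follows from (G$_1$).

\subsection{Backward contraction, distortion and regularity}
Lemma~\ref{l.markov} and \eqref{e.back} give the inequality in (P$_3$) with rate $\sigma$ and a constant $C$ independent of
$n_0$, also in the original metric. We get the normalization by taking $\beta\ge\sqrt\sigma$ and $n_0$ so large that
$C\sigma^{n_0/2}\le1$. The disks of $\Gamma^u$ and their iterates are tangent to $E^{cu}$, and $\log|\det Df|E^{cu}|$ is
H\"older. Hence (P$_3$) implies (P$_4$), and (P$_2$) implies the first part of (P$_5$). The second part is
Proposition~\ref{p.holonomy}(2), whose formula holds in any smooth metric. So $\Lambda$ is a Gibbs-Markov structure.

Let $s_0=0$ and $s_k=\sum_{j<k}R\circ F^j$. A \emph{$k$-cylinder} is a set
$E=\omega_1\cap F^{-1}\omega_2\cap\dots\cap F^{-(k-1)}\omega_k$ with $\omega_i\in\cP$. Apply Lemma~\ref{l.markov} $k$ times,
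starting from $\gamma_0$. We find that $E$ lies in a pre-disk of order $s_k$, that $f^{s_k}(E)=\gamma\cap\cC$ for a horizontal
disk $\gamma$, and that $F^k=\pi\circ f^{s_k}$ on $E$. Bounded distortion and Proposition~\ref{p.holonomy} then give a uniform
$C_2$ such that
\begin{equation}\label{e.gibbs}
C_2^{-1}m(E)\,m(B)\le m(E\cap F^{-k}B)\le C_2\,m(E)\,m(B)\qquad\text{for Borel sets }B\subset\Delta .
\end{equation}

\section{Decay estimates}\label{s.decay}

Here we complete the proof of Theorem~\ref{t.A} by a renewal argument. Define
\[
U(n)=\sum_{k\ge0}m\{s_k\le n\},\qquad B_n=\{x\in\Delta: N_n(x)\le\theta n/2\}.
\]
If $x\in B_n$ and $n$ is large, then $N_n(f^{-j_0}x)\le j_0+N_n(x)<\theta n$. Since $f^{-j_0}(\Delta)\subset D$,
Lemma~\ref{l.pliss} gives
\begin{equation}\label{e.Bn}
m(B_n)\le C\ell_n\qquad\text{for all large }n .
\end{equation}

The set $\{s_k\le n\}$ is a union of $k$-cylinders. So \eqref{e.gibbs} yields a form of Wald's identity: for measurable
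$v\ge0$ on $\Delta$,
\begin{equation}\label{e.wald}
C_2^{-1}\,U(n)\int v\,dm\le\int\sum_{k:\,s_k\le n}v\circ F^k\,dm\le C_2\,U(n)\int v\,dm .
\end{equation}

Suppose that $x\in H^4_j$ with $s_k<j\le s_{k+1}$. Then $f^{s_k}x\in H^4_{j-s_k}$. This point lies in $\gamma^s(F^kx)$, so
(G$_1$) gives $F^kx\in H^3_{j-s_k}$. Hence
\begin{equation}\label{e.count}
\#\{j:\ s_k<j\le s_{k+1},\ x\in H^4_j\}\le Z(F^kx).
\end{equation}

\begin{Lemma}\label{l.U}
There is $C>0$ such that $U(n)\ge n/C$ for all $n$. Moreover, $R$ is integrable.
\end{Lemma}

\begin{proof}
By \eqref{e.Bn} we have $m(B_n)\le1/2$ for large $n$. Then \eqref{e.count} and \eqref{e.wald} give
\[
\frac{\theta n}4\le\int_\Delta N_n\,dm\le C_2\,U(n)\int Z\,dm ,
\]
and the last integral is finite by Proposition~\ref{p.Z}. Since $U\ge1$, the first claim follows. For $v=\min\{R,n\}$, the sum
in \eqref{e.wald} is at most $2n$. Hence $\int\min\{R,n\}\,dm\le2C_2n/U(n)$, which is bounded.
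\end{proof}

\begin{Proposition}\label{p.tail}
There are $C,a>0$ such that, for all $n\ge1$,
\[
m\{R>n\}\le\frac Cn\,m(B_n)+Ce^{-an}.
\]
\end{Proposition}

\begin{proof}
We may assume that $n$ is large. Put $n'=\lfloor\theta n/4\rfloor$ and $G=\{R>n,\ Z\le n'\}$. Suppose that $s_k(x)\le n'$ and
$F^kx\in G$. Then $s_{k+1}(x)>n$, so $k$ is the last index with $s_k(x)\le n'$. Moreover, \eqref{e.count} gives
$N_n(x)\le s_k(x)+Z(F^kx)\le2n'$, so $x\in B_n$. We have shown that
\[
\sum_{k:\,s_k\le n'}1_G\circ F^k\le1_{B_n}.
\]
By \eqref{e.wald} and Lemma~\ref{l.U}, $m(G)\le C_2\,m(B_n)/U(n')\le C\,m(B_n)/n$. The set $\{Z>n'\}$ is exponentially small by
Proposition~\ref{p.Z}.
\end{proof}

By Proposition~\ref{p.holonomy}, $\leb_\gamma\{R>n\}\le C\,m\{R>n\}$ for every $\gamma\in\Gamma^u$. Theorem~\ref{t.A} follows
from Lemma~\ref{l.U}, Proposition~\ref{p.tail} and \eqref{e.Bn}.

\section{From limit laws to return times}\label{s.converse}

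In this section we prove Theorem~\ref{t.D}. Note that (2)$\Rightarrow$(3) is trivial.

\subsection{Choice of the structure}
As in \cite{AFLV,AM}, we pass to a power of $f$. Let $\varphi_q=\log\|Df^{-q}|E^{cu}\|$. The exponents along $E^{cu}$ are
positive, so $\int\varphi_k\,d\mu<0$ for some $k$. Choose a smooth $\chi$ with $\chi\ge\varphi_k/k$ on $K$ and
$\int\chi\,d\mu<0$. Cut an orbit segment of length $q$ into blocks of length $k$ and two remainders, use subadditivity, and
average over the $k$ possible positions of the blocks. This gives
\[
\varphi_q\le\sum_{i=0}^{q-1}\chi\circ f^{-i}+C_3,
\]
with $C_3$ independent of $q$. Fix $q$ such that $q\int\chi\,d\mu+C_3$ is negative, and call this number $-4c$. Put $g=f^q$ and
$\bar\chi=\chi-\int\chi\,d\mu$, and write $S^g_n$ for Birkhoff sums under $g$. Then
\begin{equation}\label{e.power}
S^g_n\varphi_q\le-4cn+S_{qn}\bar\chi+C\qquad\text{on }K .
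\end{equation}

The conditional measures of $\mu$ on unstable manifolds have positive densities; see \cite[Corollary~6.1.4]{LY} and \cite{BP}.
So there is a local unstable disk $D$ in which almost every point belongs to $K$ and is generic for $\mu$. Since $K$ is closed,
$D\subset K$. By \eqref{e.power}, the hypothesis of Theorem~\ref{t.A} holds for $g$, $D$ and $c$.

From now on, the notation of Sections~\ref{s.prelim}--\ref{s.decay} refers to $g$, with $\varphi_q$ in the role of $\varphi$. The
resulting set $\Lambda$ is also a Gibbs-Markov structure for $f$, with return time $qR$. Its SRB measure is $\mu$, because almost
every point of $\Delta$ is generic for both measures. In particular, $\nu\le C\mu$.

Let $d=\gcd\{R(\omega):\omega\in\cP\}$, $h=g^d$, $r=R/d$ and $t(n)=\nu\{r>n\}$. Condition (1) of Theorem~\ref{t.D} is equivalent
to $t(n)=O(n^{-\tau-1})$. Consider the tower
\[
\hat\Lambda=\{(y,l): y\in\Lambda,\ 0\le l<r(y)\}.
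\]
The tower map $T$ raises $l$ by one, except that it sends $(y,r(y)-1)$ to $(h^{r(y)}y,0)$. It preserves the probability $\hat\mu$
that equals $\nu/\!\int r\,d\nu$ on each level. The map $\Pi(y,l)=h^ly$ semiconjugates $T$ to $h$. The measure $\Pi_*\hat\mu$ is
$h$-invariant and absolutely continuous with respect to $\mu$. Since $\mu$ is mixing, $\Pi_*\hat\mu=\mu$.

If (1) holds, the results quoted in Section~\ref{ss.laws} thus apply to $(h,\mu)$. Using them for the observables
$\psi\circ f^j$, $0\le j<qd$, we obtain (2) and (4).

\subsection{Large deviations}\label{ss.LD}
Let $x\in B_n$, with $n$ large. By Lemma~\ref{l.pliss}, $S^g_n\varphi_q(x)\ge-cn$. By \eqref{e.power} and stable contraction,
$S_{qn}\bar\chi>cn$ on the whole of $\gamma^s(x)$. Hence $m(B_n)\le C\nu(\pi^{-1}B_n)\le C\cD_{qn}(\chi,c/q)$, and
Proposition~\ref{p.tail} gives
\begin{equation}\label{e.LD}
m\{R>n\}\le\frac Cn\,\cD_{qn}(\chi,c/q)+Ce^{-an}.
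\end{equation}
This proves (4)$\Rightarrow$(1).

\subsection{Correlations}
It remains to prove (3)$\Rightarrow$(1). Assume (3), and let $2\kappa=\min\{\tau,1/2\}$. For a smooth observable, the average of
$n$ consecutive iterates under $f$ or $h$ has variance $O(n^{-2\kappa})$. By Chebyshev's inequality and \eqref{e.LD},
$t(n)=O(n^{-1-2\kappa})$. Finitely many applications of the next result then give (1).

\begin{Proposition}\label{p.boot}
Assume (3). If $t(n)=O(n^{-1-\alpha})$ with $0<\alpha<\tau$, then $t(n)=O(n^{-1-\alpha'})$, where
$\alpha'=\min\{\tau,\alpha+\kappa\}$.
\end{Proposition}

That long excursions dominate the correlations is the principle behind the lower bounds of \cite{S,G1}. Those bounds concern
observables supported on the base of the tower, which are not available to us. We use instead a nonnegative observable on $M$ that
has a very small mean but a definite average over long excursions.

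Let $\psi\colon M\to[0,1]$ be smooth, and put $\eta=\int\psi\,d\mu$. Constants denoted by $C_\psi$ may depend on $\psi$. Given
$n\ge1$, define on the tower, for $i\ge1$,
\[
X_i=\frac1n\sum_{j=in}^{(i+1)n-1}\psi\circ h^j\circ\Pi-\eta .
\]
Let $\Omega_i$ be the set of points that do not visit the base $\{l=0\}$ at any time in $[(i+2)n,(i+3)n)$. By invariance,
\begin{equation}\label{e.gap}
\hat\mu(\Omega_i)=\hat\mu\{(y,l): l\ge1,\ r(y)\ge l+n\}=\frac1{\int r\,d\nu}\sum_{k\ge n}t(k).
\end{equation}

\begin{Lemma}\label{l.decouple}
Under the assumptions of Proposition~\ref{p.boot}, if $i'\ge i+5$ and $\eps>0$, then
\[
\eps^2\,\hat\mu\big(\Omega_i\cap\{X_i\ge\eps,\ X_{i'}\ge\eps\}\big)\le\eta\,\hat\mu(\Omega_i)+C_\psi n^{-\alpha'} .
\]
\end{Lemma}

\begin{proof}
We use Young's theorem \cite[Theorem~3]{Y2} on the quotient of the tower by stable disks. Since $\gcd r=1$ and
$t(n)=O(n^{-1-\alpha})$, it gives
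\begin{equation}\label{e.young}
\Big|\int v\,(Y\circ T^n)\,d\hat\mu-\int v\,d\hat\mu\int Y\,d\hat\mu\Big|\le C\|v\|_{\rm Lip}\|Y\|_\infty\,n^{-\alpha}
\end{equation}
for functions $v,Y$ constant on stable disks. Here $\|v\|_{\rm Lip}$ is the Lipschitz norm in the usual symbolic metric.

Up to a null set, the complement of $\Omega_i$ is a disjoint union of sets $\hat E=\{(y,l):\pi y\in E\}$. Here $l$ is fixed, and the
cylinder $E$ prescribes the itinerary up to the first visit to the base in $[(i+2)n,(i+3)n)$. Let $u$ be the time of this visit.

The terms of $X_i$ correspond to times between $n$ and $u-n$. By (P$_2$) and (P$_3$), the oscillation of $X_i$ on $\hat E$ is at most
$C_\psi e^{-an}$.

Next, write $X_{i'}=Y\circ T^{u+n}$. Since $i'\ge i+5$, the function $Y$ is an average of functions $\psi\circ h^j\circ\Pi-\eta$ with
$j\ge n$. It has mean zero and, by (P$_2$), it is within $C_\psi e^{-an}$ of a function that is bounded by $1$ and constant on stable
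disks. In the quotient tower, $T^u$ sends the normalized restriction of $\hat\mu$ to $\hat E$ to a probability on the base. By bounded
distortion, its density $v$ has uniformly bounded Lipschitz norm. So \eqref{e.young} gives
$|\int_{\hat E}X_{i'}\,d\hat\mu|\le C_\psi n^{-\alpha}\hat\mu(\hat E)$.

Replacing $X_i$ by its mean over $\hat E$, we obtain
\[
\Big|\int_{\hat E}X_iX_{i'}\,d\hat\mu\Big|\le C_\psi n^{-\alpha}\int_{\hat E}|X_i|\,d\hat\mu+C_\psi e^{-an}\hat\mu(\hat E).
\]
The variance bound gives $\int|X_i|\,d\hat\mu\le C_\psi n^{-\kappa}$. Summing over $\hat E$, we find that the integral of $X_iX_{i'}$
over the complement of $\Omega_i$ is at most $C_\psi n^{-\alpha-\kappa}$ in absolute value. By (3), the integral over the whole tower is
at most $C_\psi n^{-\tau}$ in absolute value. Therefore $\int_{\Omega_i}X_iX_{i'}\,d\hat\mu\le C_\psi n^{-\alpha'}$. Finally, both
factors take values in $[-\eta,1]$, so $X_iX_{i'}+\eta\ge0$. The lemma follows from Markov's inequality on $\Omega_i$.
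\end{proof}

Define $\eps_0$ by $4\eps_0=c/(L+2c)$. Fix an integer $J>4/\eps_0$ and put $J'=J+4$. It is essential that these numbers do not depend
on $\psi$.

\begin{Lemma}\label{l.detect}
There are smooth functions $\psi\colon M\to[0,1]$, with $\eta$ arbitrarily small, for which the following holds for all large $n$. If
$r(y)>J'n$, $Z(\pi y)<\theta dJn$ and $0\le l<n$, then
\[
(y,l)\in\Omega_i\cap\{X_i\ge\eps_0,\ X_{i'}\ge\eps_0\}
\]
for some $1\le i,i'\le J$ with $i'\ge i+5$.
\end{Lemma}

\begin{proof}
Let $k_0$ be a large multiple of $d$, and put $\xi=S^g_{k_0}\varphi_q/k_0$ on $K$. Choose $\psi$ equal to $1$ on $\{\xi\ge-2c\}$ and to
$0$ on $\{\xi\le-3c\}$. By \eqref{e.power} and the ergodic theorem, $\eta\to0$ as $k_0\to\infty$. We may thus assume that
$\eta\le\eps_0$. Note that
\begin{equation}\label{e.xi}
\xi\le-2c+(L+2c)\psi\qquad\text{on }K .
\end{equation}

Let $(y,l)$ be as in the statement. Then $N_{dJn}(\pi y)\le Z(\pi y)<\theta dJn$. By Lemma~\ref{l.pliss} and stable contraction,
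$S^g_{dJn}\varphi_q(y)\ge-cdJn-C$. Since $k_0$ is a multiple of $d$,
\[
\sum_{j<Jn}\xi(h^jy)\ge\frac1dS^g_{dJn}\varphi_q(y)-2Lk_0\ge-cJn-C_\psi .
\]
By \eqref{e.xi}, $\sum_{j<Jn}\psi(h^jy)\ge4\eps_0Jn-C_\psi$. Discarding the first $n+l<2n$ terms, we get for large $n$
\[
\sum_{i=1}^J\big(X_i(y,l)+\eta\big)\ge4\eps_0J-3>2\eps_0J+5 .
\]
Each term on the left is at most $1$, and is less than $2\eps_0$ unless $X_i\ge\eps_0$. So $X_i(y,l)\ge\eps_0$ for at least six indices,
and two of these differ by at least five. Finally, $(y,l)\in\Omega_i$ for all $i\le J$, because $l+(J+3)n<r(y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.boot}]
Put $A=J^2\eps_0^{-2}$. Choose $\psi$ as in Lemma~\ref{l.detect}, with $\eta$ so small that
\begin{equation}\label{e.eta}
A\eta\,(1+1/\alpha)\,(2J')^{1+\alpha'}\le1/2 .
\end{equation}
By Proposition~\ref{p.Z}, the points $(y,l)$ of Lemma~\ref{l.detect} form a set of measure at least
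$n\,(t(J'n)-Ce^{-an})/\!\int r\,d\nu$. Combining the two lemmas with \eqref{e.gap}, we obtain
\begin{equation}\label{e.rec}
t(J'n)\le\frac{A\eta}n\sum_{k\ge n}t(k)+C_\psi n^{-1-\alpha'} .
\end{equation}
After enlarging $C_\psi$, this holds for all $n\ge1$.

For $\eps>0$, let $w_\eps(n)=n^{-1-\alpha'}+\eps n^{-1-\alpha}$ and $M_\eps=\sup_{n\ge1}t(n)/w_\eps(n)$. By hypothesis, $M_\eps$ is
finite. We have $\sum_{k\ge n}w_\eps(k)\le(1+1/\alpha)\,n\,w_\eps(n)$. Given $k\ge J'$, let $n=\lfloor k/J'\rfloor$. Then
$t(k)\le t(J'n)$ and $w_\eps(n)\le(2J')^{1+\alpha'}w_\eps(k)$. So \eqref{e.rec} and \eqref{e.eta} give
\[
t(k)\le\big(M_\eps/2+C'\big)\,w_\eps(k),
\]
with $C'$ independent of $\eps$. Taking $C'\ge(J')^{1+\alpha'}$, we have the same bound for $k<J'$. Hence $M_\eps\le2C'$. Letting
$\eps\to0$, we conclude that $t(n)\le2C'n^{-1-\alpha'}$.
\end{proof}

This completes the proof of Theorem~\ref{t.D}.

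\section{Optimality}\label{s.example}

We use the solenoid with intermittency of \cite{AP1}. Given $\tau>0$, put $\alpha=1/(\tau+1)$. Let $g$ be a degree two map of
$\mathbb R/\mathbb Z$ with $g(x)=x+x|x|^\alpha$ near $0$, which is $C^2$ and satisfies $g'>1$ away from $0$. It has a unique absolutely
continuous invariant probability $\bar\mu$. The density is bounded below, and is comparable to $|x|^{-\alpha}$ near $0$; see \cite{Th} and
\cite[Section~6]{Y2}. By \cite{Y2,BS}, for H\"older $\psi$ and $\eps>0$,
\begin{equation}\label{e.mld}
\bar\mu\Big\{\sup_{k\ge n}\Big|\frac1kS^g_k\psi-\int\psi\,d\bar\mu\Big|>\eps\Big\}=O(n^{-\tau}).
\end{equation}
For small $\lambda_0>0$, the map $f(x,z)=(g(x),\lambda_0z+e^{2\pi ix}/2)$ embeds the solid torus $\mathbb R/\mathbb Z\times\{|z|\le1\}$ in
its interior. Let $K$ be its attractor. It is transitive, and only a neighbourhood of it is relevant to our statements.

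\begin{Proposition}\label{p.sharp}
For a suitable metric and $c>0$, the set $K$ is partially hyperbolic and contains a local unstable disk $D$ with
$\leb_D\{\cE>n\}=O(n^{-\tau})$. No Gibbs-Markov structure $\Lambda\subset K$ satisfies $\leb_\gamma\{R>n\}=o(n^{-\tau-1})$.
\end{Proposition}

\begin{proof}
Use the metric $dx^2+\eps^2|dz|^2$ with $\eps$ small. The vertical bundle $E^s$ is contracted by $\lambda_0$, and $g'\ge1$. So $K$ is
partially hyperbolic with $E^{cu}$ almost horizontal, and $\varphi(f(x,z))$ is uniformly as close to $-\log g'(x)$ as we wish. Let
$D\subset K$ be a local unstable curve that is a graph over an arc, and let $c=\frac12\int\log g'\,d\bar\mu$. The first claim follows from
\eqref{e.mld} with $\psi=\log g'$.

Suppose that $\Lambda\subset K$ has tail $o(n^{-\tau-1})$. The SRB measure $\mu_\Lambda$ projects to an absolutely continuous invariant
measure on the circle, hence to $\bar\mu$. By (P$_3$), the successive return times satisfy $\|Df^{s_k}\|\ge\beta^{-s_k}$ at $\nu$ almost
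every point. On the other hand, $\|Df^n(x,z)\|\le C(g^n)'(x)$, since $g'\ge1$.

Let $I$ be a neighbourhood of $0$ on which $g'\le\beta^{-1/2}$, and let $n$ be large. Consider an orbit in the tower over $\Lambda$ whose
projection to the circle stays in $I$ at times $0,\dots,3n$. By the two derivative bounds, it cannot visit the base both in $[0,n)$ and in
$[2n,3n)$. As in \eqref{e.gap}, such orbits have measure at most
\[
C\sum_{k\ge n}\nu\{R>k\}=o(n^{-\tau}).
\]
However, for small $\eps_1>0$, every $x$ with $|x|\le\eps_1n^{-1/\alpha}$ stays in $I$ for $3n$ iterates. These points have $\bar\mu$
measure at least $C^{-1}n^{-(1-\alpha)/\alpha}=C^{-1}n^{-\tau}$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} J. F. Alves, \emph{Nonuniformly hyperbolic attractors: geometric and probabilistic aspects}, Springer, 2020.

\bibitem{ABV} J. F. Alves, C. Bonatti, M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly
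expanding}, Invent. Math. \textbf{140} (2000), 351--398.

\bibitem{ADL} J. F. Alves, C. L. Dias, S. Luzzatto, \emph{Geometry of expanding absolutely continuous invariant measures and the liftability
problem}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{30} (2013), 101--120.

\bibitem{ADLP} J. F. Alves, C. L. Dias, S. Luzzatto, V. Pinheiro, \emph{SRB measures for partially hyperbolic systems whose central direction
is weakly expanding}, J. Eur. Math. Soc. \textbf{19} (2017), 2911--2946.

\bibitem{AFLV} J. F. Alves, J. M. Freitas, S. Luzzatto, S. Vaienti, \emph{From rates of mixing to recurrence times via large deviations}, Adv.
Math. \textbf{228} (2011), 1203--1236.

\bibitem{AL} J. F. Alves, X. Li, \emph{Gibbs-Markov-Young structures with (stretched) exponential tail for partially hyperbolic attractors},
Adv. Math. \textbf{279} (2015), 405--437.

\bibitem{ALP} J. F. Alves, S. Luzzatto, V. Pinheiro, \emph{Markov structures and decay of correlations for non-uniformly expanding dynamical
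systems}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{22} (2005), 817--839.

\bibitem{AM} J. F. Alves, J. S. Matias, \emph{From decay of correlations to recurrence times in systems with contracting directions},
arXiv:2401.06024.

\bibitem{AMM} J. F. Alves, J. S. Matias, I. Melbourne, \emph{Martingale methods for maximal large deviations and Young towers},
arXiv:2605.05968.

\bibitem{AP1} J. F. Alves, V. Pinheiro, \emph{Slow rates of mixing for dynamical systems with hyperbolic structures}, J. Stat. Phys.
\textbf{131} (2008), 505--534.

\bibitem{AP2} J. F. Alves, V. Pinheiro, \emph{Gibbs-Markov structures and limit laws for partially hyperbolic attractors with mostly expanding
central direction}, Adv. Math. \textbf{223} (2010), 1706--1730; arXiv:0908.4570.

\bibitem{BP} L. Barreira, Ya. Pesin, \emph{Nonuniform hyperbolicity}, Cambridge University Press, 2007.

\bibitem{BS} L. A. Bunimovich, Y. Su, \emph{Maximal large deviations and slow recurrences in weakly chaotic systems}, arXiv:2208.03603.

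\bibitem{G1} S. Gou\"ezel, \emph{Sharp polynomial estimates for the decay of correlations}, Israel J. Math. \textbf{139} (2004), 29--65.

\bibitem{G2} S. Gou\"ezel, \emph{Decay of correlations for nonuniformly expanding systems}, Bull. Soc. Math. France \textbf{134} (2006), 1--31.

\bibitem{HPS} M. W. Hirsch, C. C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{KKM} A. Korepanov, Z. Kosloff, I. Melbourne, \emph{Explicit coupling argument for non-uniformly hyperbolic transformations}, Proc. Roy.
Soc. Edinburgh Sect. A \textbf{149} (2019), 101--130.

\bibitem{LY} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms, I}, Ann. of Math. \textbf{122} (1985), 509--539.

\bibitem{Mel} I. Melbourne, \emph{Large and moderate deviations for slowly mixing dynamical systems}, Proc. Amer. Math. Soc. \textbf{137} (2009),
1735--1741.

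\bibitem{MN1} I. Melbourne, M. Nicol, \emph{Large deviations for nonuniformly hyperbolic systems}, Trans. Amer. Math. Soc. \textbf{360} (2008),
6661--6676.

\bibitem{MN2} I. Melbourne, M. Nicol, \emph{A vector-valued almost sure invariance principle for hyperbolic dynamical systems}, Ann. Probab.
\textbf{37} (2009), 478--505.

\bibitem{S} O. Sarig, \emph{Subexponential decay of correlations}, Invent. Math. \textbf{150} (2002), 629--653.

\bibitem{Th} M. Thaler, \emph{Estimates of the invariant densities of endomorphisms with indifferent fixed points}, Israel J. Math. \textbf{37}
(1980), 303--314.

\bibitem{Y1} L.-S. Young, \emph{Statistical properties of dynamical systems with some hyperbolicity}, Ann. of Math. \textbf{147} (1998), 585--650.

\bibitem{Y2} L.-S. Young, \emph{Recurrence times and rates of mixing}, Israel J. Math. \textbf{110} (1999), 153--188.

\end{thebibliography}
\end{document}
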